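\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fY}{\mathfrak{Y}}
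\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\MUhat}{\widehat{MU}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lf}{\mathit{lf}}

\title[The Kontsevich--Manin axioms in Morava-local theories]{The Kontsevich--Manin axioms in \\ Morava-local theories and $p$-complete cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. We show that the Gromov--Witten invariants of a closed symplectic manifold, with values in a complex oriented $K_p(h)$-local theory, form a cohomological field theory with unit once the virtual class is multiplied by an explicit characteristic class of the domain curve. The splitting, genus reduction and forgetful axioms then hold in all genera in their classical form, with the undeformed Poincar\'e pairing. For $p=2$ we prove that no symmetric correction has this effect, already for the projective line, and we give a substitute for curves with a distinguished output. Letting the height $h$ tend to infinity extends the constructions to $p$-complete complex cobordism, and hence to every $p$-complete complex oriented theory.
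\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Rational Gromov--Witten invariants satisfy the axioms of Kontsevich and Manin \cite{KM}; see \cite{Behrend} for projective varieties and \cite{Hirschi} for a treatment of symplectic manifolds. In other cohomology theories the axioms are disturbed by the formal group. Givental and Lee \cite{Givental,Lee} restored them in the $K$-theory of varieties by deforming the pairing, and Coates and Givental \cite{CG} described the disturbance in rational cobordism. Abouzaid, McLean and Smith \cite{AMS} defined invariants of all closed symplectic manifolds in complex $K$-theory and in complex oriented theories $\bE$ which are local for a Morava $K$-theory $K_p(h)$. In the latter case, for odd $p$, they obtained an associative product, an implicit splitting axiom, and an action of the operad of curves with one output on the enlarged space $E^*(X)[[z]]$. They left open an explicit genus reduction axiom and any form of the forgetful axiom, which even in complex $K$-theory they proved only in genus zero.

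Abouzaid and Bai \cite{AB} have since defined invariants in complex cobordism, using resolutions of singularities which are not compatible with products \cite[\S1.5]{AB}. Bai and Xu have constructed integer-valued invariants and an associative product over $\bZ$ \cite{BX,BX2}, and Yan \cite{Yan} has computed Morava-local multiple cover contributions. Ellis-Bloor \cite{EB} has found the string equation for the cobordism of $\Mbar_{0,n}$; it has an extra term for each boundary divisor.

Let $(X,\omega)$ be any closed symplectic manifold.
\begin{itemize}
\item In Section \ref{sec:classes} we write down a unit $c_{g,n}$ in the $MU[1/2]$-cohomology of the stack of prestable curves, equal to $1$ on stable curves. We determine its behaviour under cutting a node and adding a marked point.

\item In Section \ref{sec:GW} we cap the virtual class with $c_{g,n}$ to obtain
\[
\Omega_{g,n}(\beta)\in E^*(\Mbar_{g,n}\times X^n)
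\]
for any $K_p(h)$-local $\bE$ with $p$ odd. These classes satisfy the symmetry, splitting, genus reduction, forgetful and unit axioms, and the formal group does not appear in the statements. In particular quantum $\bE$-theory is a Frobenius algebra for the classical pairing, with unit $1$. We also prove the forgetful axiom in complex $K$-theory in all genera.

\item In Section \ref{sec:two} we show that the hypothesis on $p$ is necessary: for $p=2$ and every height, no symmetric correction of the virtual classes of $\bP^1$ satisfies these axioms. After distinguishing an output we nonetheless obtain, at all primes, an action of the Deligne--Mumford operad without the variable $z$. This gives an associative unital quantum product even for the non-commutative theory $K_2(h)$.

\item In Section \ref{sec:MU} we remove the locality hypothesis. Invariants with the same properties exist in $p$-complete complex cobordism, and so for instance in cohomology with coefficients in $\bZ_p$ or $\bF_p$.
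\end{itemize}

The precise statements are Theorems \ref{thm:main}, \ref{thm:obstruction}, \ref{thm:rooted} and \ref{thm:MU}.

The class $c_{g,n}$ is essentially a product over the nodes of the domain. Its factors are chosen so that the sums attached to chains and trees of rational curves telescope. Rationally, twisting by classes supported at the nodes goes back to \cite{CG}; see also \cite{Tonita}. Integrally the product needs a definition, because monodromy permutes the nodes. We define it by evaluating the spectrum of units of $MU[1/2]$ on Pontryagin--Thom maps of the kind studied in \cite{EG}. The use of large heights to approximate other theories comes from \cite{ABl,AMS21}. Our limit is taken along an ultrafilter, a device applied in \cite{BSS} to the prime instead of the height. All analytic input is quoted from \cite{AMS} and is listed in Section \ref{sec:charts}.

\begin{remark}
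We do not treat descendants or the divisor axiom, and we do not obtain invariants in uncompleted $MU[1/2]$. The classes of Section \ref{sec:MU} involve universal choices, made independently of $X$, and we do not compare them with those of \cite{AB,BX}. Nor do we claim that $c_{g,n}$ lies in the tautological ring of \cite[\S5.3]{AMS}.
\end{remark}

\begin{example}
Take a theory in which $2$ is invertible and the formal inverse is $u\mapsto -u$, so that $[\bP^1]=0$. The three-pointed degree one stable maps to $\bP^1$ which send the first point to $0$ form the blow-up of $\bP^1\times\bP^1$ at a point. This surface has class $-[\bP^2]$, which is non-zero in $K_3(1)$, whereas the unit axiom asks for zero. On this surface
\[
c_{0,3}=1-[\bP^2]\sum_D [D]\, b_D ,
\]
where $D$ runs over the four boundary divisors and $b_D$ is the Euler class of the tangent line, at the node, to the component of degree one. These lines have degrees $-1,-1,1,0$, so the corrected invariant is $-[\bP^2]+[\bP^2]=0$.
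\end{example}

\section{Background and local models}

\subsection{Conventions}

Ring spectra are homotopy commutative unless we say otherwise. In a complex oriented theory $R$ we write $e(L)$ for the Euler class of a line bundle, $F$ for the formal group law, and $\bar u$ for the formal inverse of $u$. The orientation is \emph{odd} if $\bar u=-u$. If $2$ is invertible, $\frac12(e(L)-e(L^{-1}))$ is an odd orientation.

Until Section \ref{sec:GW}, spaces are complex analytic orbispaces, usually with an action of a compact Lie group. We suppress the group: choices are made invariantly, and cohomology is that of the Borel construction. For $K\subset P$ closed, put $R^*(P|K)=R^*(P,P\setminus K)$. When $P$ is smooth this is the locally finite homology $R^{\lf}_*(K)$. A local complete intersection $Y$ has a fundamental class $[Y]\in R^{\lf}_*(Y)$, which for the zero locus of a regular section is the localised Euler class.

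Fundamental classes, proper representable push-forwards and Pontryagin--Thom maps exist at the level of spectra and commute with smooth base change. They therefore extend to Artin stacks by descent from an atlas; see \cite{EG,Khan}. When $2$ is invertible, pull-back to a double cover identifies each of the groups above with the invariant part of the group upstairs.

\begin{lemma}\label{lem:difference}
Let $\tau\colon\tilde Y\to Y$ be a proper representable map of local complete intersections which is an isomorphism away from a closed subspace $K\subset Y$. Let $\theta\in 1+R^0(Y|K)$ and $\tilde\theta\in 1+R^0(\tilde Y|\tau^{-1}K)$. Then $\tau_*(\tilde\theta\cap[\tilde Y])-\theta\cap[Y]$ has a canonical lift to $R^{\lf}_*(K)$. The lift commutes with smooth base change, and in particular depends only on a neighbourhood of $K$.
\end{lemma}

\begin{proof}
The fibre sequence of spectra $R^{\lf}(K)\to R^{\lf}(Y)\to R^{\lf}(Y\setminus K)$ is natural for smooth base change. The isomorphism over $Y\setminus K$ gives a null-homotopy of the restriction of $\tau_*[\tilde Y]-[Y]$, and hence a lift of this difference. The remaining terms are given with support in $K$.
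\end{proof}

\subsection{Norms}

For the rest of this section $R$ is $MU$ or $MU[1/2]$. These are $E_\infty$ rings, so their units form a spectrum $gl_1R$ \cite{May}. The group
\[
\cG(P|K):=(gl_1R)^0(P,P\setminus K)
\]
is the multiplicative group of those expressions $1+y$, with $y\in R^0(P|K)$, which are invertible at every point of $P$.

Let $\epsilon\colon\hat P\to P$ be a representable local diffeomorphism, and let $K\subset\hat P$ be closed and proper over $P$. The usual construction of the transfer gives a stable map $P/(P\setminus\epsilon K)\to\hat P/(\hat P\setminus K)$, and so a homomorphism
\[
\Nm\colon\cG(\hat P|K)\to\cG(P|\epsilon K).
\]
Like any transfer, it is transitive and commutes with arbitrary base change and with enlarging $K$. It takes a disjoint union to a product, and is the excision isomorphism when $\epsilon$ is injective near $K$. Informally, it multiplies over the sheets of $\epsilon$.

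Let $W\subset P$ be a closed complex submanifold. Suppose that the Euler class of its normal bundle is given by a non-zero power series $\eta$ in the Euler classes of some line bundles on $W$. For a power series $g$ of degree zero with $g\equiv1 \bmod \eta$, put
\[
\langle g\rangle_W=1+[W]\cdot\frac{g-1}{\eta}\in\cG(P|W),
\]
where $[W]$ is the Thom class and the division takes place in the power series ring. This class restricts to $g$ on $W$ and is multiplicative in $g$. If $W\to P$ is only a proper immersion, we form $\langle g\rangle_W$ on a tubular neighbourhood $\hat P$ and write $\Nm_W(g)$ for its norm. Equivalently, $\Nm_W(g)$ is the pull-back of $\langle g\rangle_W$ along the Pontryagin--Thom map of the immersion. It commutes with transverse base change.

\subsection{Chains of nodes}\label{sec:chains}

Let $\fN$ be the stack whose objects are locally sequences of maps of line bundles
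\[
L_0\xleftarrow{\ t_1\ }L_1\xleftarrow{\ t_2\ }\cdots\xleftarrow{\ t_k\ }L_k ,
\]
where an invertible $t_i$ may be deleted by identifying its source and target. We always bound $k$ by some fixed integer. This is the product of $B\bC^*$ with a stack of expanded pairs \cite{ACFW}. It has \'etale charts $[\bC^k/(\bC^*)^{k+1}]$, and one stratum $B(\bC^*)^{k+1}$ for each $k\geq0$, namely the origin of the $k$th chart. Put $u_i=e(L_i)$. The first and last of these classes, $u_0$ and $u_k$, are defined on all of $\fN$. Let $\fD\subset\fN$ be the divisor $t_1\cdots t_k=0$.

The next lemma is the analogue of a fact about Chow rings, for which see \cite{Oesinghaus}.

\begin{lemma}\label{lem:detect}
If $K\subset\fN$ is a closed union of strata, then restriction to the strata embeds $R^*(\fN|K)$ in $\prod_k R^*[[u_0,\dots,u_k]]$.
\end{lemma}

\begin{proof}
Let $y$ be supported on the strata of index at least $k$. On the open union of the strata of index at most $k$, it is the Thom class of the $k$th stratum times a power series $g$. Its restriction to that stratum is $g\prod_iF(u_{i-1},\bar u_i)$. If this vanishes then $g=0$, since the power series ring is a domain. In that case $y$ comes from a class supported on the strata of index at least $k+1$, and we continue inductively.
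\end{proof}

Call a family $\cC\to B$ of prestable curves \emph{versal} if the classifying map to the stack $\fM_{g,n}$ of all such curves is smooth. Then $\cC$ is smooth. Let $Z\subset\cC$ be the locus of nodes, with tangent lines $T',T''$ to the two branches, and put
\[
a=e(T'),\qquad b=e(T'').
\]
The normal bundle of $Z$ in $\cC$ is $T'\oplus T''$, and $Z\to B$ is a proper immersion with normal bundle $T'\otimes T''$.

Suppose that we contract some trees of rational curves in $\cC$. Consider a node of the contracted family, with ordered branches and coordinates $x,y$ along them. The nodes of $\cC$ which lie above it and separate its two branches form a chain $z_1,\dots,z_k$. They have local equations $x_iy_i=t_i$, and up to units
\begin{equation}\label{eq:coords}
x=t_1\cdots t_{i-1}\,x_i,\qquad y=y_i\,t_{i+1}\cdots t_k,\qquad xy=t_1\cdots t_k .
\end{equation}
Work near the locus where the given node persists. Let $L_0$ be an extension (a $C^\infty$ one suffices) of the tangent line to its first branch, and let $L_i=L_{i-1}(-\{t_i=0\})$. Since the chain is ordered, these local data define a submersion to $\fN$. By \eqref{eq:coords},
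\begin{equation}\label{eq:tangent}
(T',T'')=(L_{i-1},L_i^{-1})\ \text{ at } z_i,\qquad (T',T'')=(L_0,L_k^{-1})\ \text{ at the given node.}
\end{equation}
In the same way, the chain of nodes separating a marked point from the uncontracted part of the curve defines a submersion to $\fN$. In that case $L_k$ and $L_0$ are the tangent lines at the marked point before and after contraction.

\section{Corrected classes for prestable curves}\label{sec:classes}

In this section $R=MU[1/2]$. Until Section \ref{sec:orientation} it carries the odd orientation obtained from the standard one.

\subsection{The correction}

Since $F(u,-u)=0$, we may define
\[
U(a,b)=\frac{F(a,b)}{a+b},\qquad \rho(u)=U(u,-u)^{-1/2}.
\]
Both are power series with constant term $1$. The first is symmetric and satisfies $U(a,0)=1$, and the second is even. The two series
\[
f(a,b)=U(a,b)\,\rho(a)\rho(b),\qquad \lambda(a,b)=U(a,b)\,\rho(b)^2
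\]
equal $1$ when $b=-a$, so they are congruent to $1$ modulo $F(a,b)$.

Assume that $2g-2+n>0$ or $(g,n)=(0,2)$. A \emph{tail node} is a node which cuts off a subcurve of genus zero with no marked point. We order its branches so that the second lies on that subcurve. Tail nodes form an open and closed subset $Z^{\mathrm{tail}}\subset Z$. At the other nodes the branches are ordered only on a double cover, but $\langle f\rangle$ descends uniquely because $f$ is symmetric. Let $T_i$ be the tangent line at the $i$th marked point $p_i$.

\begin{defn}
For a versal family $\cC$, put
\[
A(\cC)=\Nm_{Z^{\mathrm{tail}}}(\lambda)\cdot\Nm_{Z\setminus Z^{\mathrm{tail}}}(f)\cdot\prod_{i=1}^n\rho(e(T_i)).
\]
Let $A_{g,n}\in R^0(\fM_{g,n})^\times$ be this class for the universal family. If $2g-2+n>0$ and $\st\colon\fM_{g,n}\to\Mbar_{g,n}$ is stabilisation, the \emph{correction} is
\[
c_{g,n}=A_{g,n}\big/\st^*\big(A_{g,n}|_{\Mbar_{g,n}}\big).
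\]
\end{defn}

The class $c_{g,n}$ is $\Sym_n$-invariant and restricts to $1$ on $\Mbar_{g,n}$.

Let $B$ be a smooth quasi-projective variety carrying a family of stable maps to a projective space, whose domains form a versal family $\pi\colon\cC\to B$. For $2g-2+n>0$, let $\phi\colon\Mbar'\to\Mbar_{g,n}$ be one of the maps
\begin{equation}\label{eq:phi}
\Mbar_{g_1,n_1+1}\times\Mbar_{g_2,n_2+1}\to\Mbar_{g,n},\qquad
\Mbar_{g-1,n+2}\to\Mbar_{g,n},\qquad
\Mbar_{g,n+1}\to\Mbar_{g,n}.
\end{equation}
For the two gluing maps, let $B'$ parametrise points of $B$ together with a node, with ordered branches, such that cutting at the node gives a curve of the type classified by $\Mbar'$. For the forgetful map, let $B'=\cC$. In each case $B'$ carries a versal family of prestable curves of the type of $\Mbar'$. Write $c$ for the correction on $B$ and $c'$ for that on $B'$; in the first case $c'$ is the product of the corrections of the two pieces. Stabilisation gives a proper representable map
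\[
\tau\colon B'\to Y:=\Mbar'\times_{\Mbar_{g,n}}B .
\]
The space $Y$ is a local complete intersection, because $\st$ is flat \cite[Proposition 3]{Behrend}.

\begin{theorem}\label{thm:universal}
In all three cases, $\tau_*(c'\cap[B'])=c\cap[Y]$ in $R^{\lf}_*(Y)$. If instead $(g,n)=(0,2)$, then $\pi_*(c_{0,3})=0$ in $R^*(B)$.
\end{theorem}

\subsection{Cutting a node}\label{sec:cut}

\begin{proof}[Proof of Theorem \ref{thm:universal} for the gluing maps]
Extend the immersion $\phi$ to a local diffeomorphism from a tubular neighbourhood of $\Mbar'$, and let $\hat B\to B$ be its pull-back. The chain of nodes above the distinguished node defines a submersion $\hat B\to\fN$. The space $Y$ is the preimage of $\fD$, and $\tau$ is the pull-back of the normalisation $\nu\colon\tilde\fD\to\fD$.

Over $\hat B$ the nodes of the chain form an open and closed subset of $Z$, and none of them is a tail node. By \eqref{eq:tangent}, we can therefore write
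\[
c=c_{\mathrm{rest}}\cdot\mu,\qquad \mu=\Nm_{\tilde\fD}(f)\big/f(u_0,-u_k),
\]
where $\mu$ is pulled back from $\fN$, and $c_{\mathrm{rest}}$ collects the factors from the marked points and from all other nodes of the curve and of its stabilisation.

Now cut the curve at $z_i$. This changes neither the tangent lines at the other nodes and marked points, nor which nodes are tail nodes. The stabilisation of the cut curve is the old stabilisation, cut at the distinguished node. Hence $c'=\tau^*c_{\mathrm{rest}}\cdot\mu'$, where $\mu'$ accounts for the remaining nodes of the chain and the two new marked points. The class $\mu'$ is pulled back from $\tilde\fD$, and on the branch $t_i=0$ of the $k$th chart it is
\[
\mu'_i=\frac{\rho(u_{i-1})\rho(u_i)}{\rho(u_0)\rho(u_k)}\prod_{j\neq i}f(u_{j-1},-u_j).
\]

By the projection formula it remains to prove $\nu_*\mu'=\mu\cdot[\fD]$ in $R^*(\fN|\fD)$. By Lemma \ref{lem:detect} we may restrict to the $k$th stratum. With $\Pi=\rho(u_0)^{-1}\rho(u_k)^{-1}\prod_jf(u_{j-1},-u_j)$, we find
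\begin{equation}\label{eq:telescope}
\sum_{i=1}^kF(u_{i-1},-u_i)\,\mu'_i=\Pi\sum_{i=1}^k(u_{i-1}-u_i)=\Pi\,(u_0-u_k)=\mu\,F(u_0,-u_k),
\end{equation}
as required.
\end{proof}

This argument does not require $Y$ to have strict normal crossings. It uses only that the branches through each point are ordered, which also holds for a non-separating node.

\subsection{Adding a marked point}

Let $\pi\colon\cC\to B$ be any versal family of finite type, and let $\cC^+\to\cC$ be the associated family with $n+1$ marked points. Its fibres acquire a bubble when the new point meets a node or an old marked point. Since $U\equiv1\bmod ab$, we can define
\[
\theta=\langle U(a,b)^{-1}\rangle_Z\in\cG(\cC|Z).
\]
Let $T^{\st}_{n+1}$ be the tangent line at the new point of the stabilisation of $\cC^+$.

\begin{prop}\label{prop:add}
We have $A(\cC^+)=\theta\cdot\pi^*A(\cC)\cdot\rho(e(T^{\st}_{n+1}))$ in $R^0(\cC)$.
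\end{prop}

\begin{proof}
Let $\cC^\circ\to\cC$ be the family obtained from $\cC^+$ by erasing the new point, without contracting anything.

\emph{Step 1: the new point.} The nodes which are tail nodes of $\cC^\circ$ but not of $\cC^+$ form the chain separating the new point from the stable part of $\cC^+$. So $A(\cC^+)/A(\cC^\circ)$ is pulled back from the class $\rho(u_k)\Nm_{\tilde\fD}(f/\lambda)$ on $\fN$. On the $k$th stratum this is $\rho(u_k)\prod_i\rho(u_{i-1})/\rho(u_i)=\rho(u_0)$. Lemma \ref{lem:detect} gives
\[
A(\cC^+)=A(\cC^\circ)\cdot\rho(e(T^{\st}_{n+1})).
\]
It remains to compare $A(\cC^\circ)$ with $\pi^*A(\cC)$.

\emph{Step 2: the old marked points.} Over the section $p_i\subset\cC$, the family $\cC^\circ$ has one extra node, which is not a tail node. It forms a chain with $k\leq1$, in which $L_0=\pi^*T_i$ and $L_1$ is the new tangent line at $p_i$. By Lemma \ref{lem:detect}, this node and the change of tangent line together contribute
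\[
\big\langle f(u_0,-u_1)\rho(u_1)/\rho(u_0)\big\rangle_{p_i}=\big\langle\lambda(u_0,-u_1)\big\rangle_{p_i}
\]
to the ratio. The bubble has three special points in $\cC^+$, so $L_1$ is trivial along the section. Since $\lambda(u_0,0)=1$ as a power series, the contribution is $1$.

\emph{Step 3: the old nodes.} Every other node of $\cC^\circ$ lies above a node of $\cC$, and is a tail node exactly when that node is. Let $\hat B\to B$ be a tubular neighbourhood of the immersion $Z\to B$, and put $\hat\cC=\hat B\times_B\cC$ and $K=Z\times_B\cC$. Write $w$ for $\lambda$ or $f$, according to the component of $Z$. By transitivity and base change, the remaining factor of the ratio is the norm along $\hat\cC\to\cC$ of a class $\delta\in\cG(\hat\cC|K)$. Here $\delta$ is the norm of $w$ over the nodes above the distinguished node, divided by the pull-back of $\langle w\rangle_Z$.

We claim that $\delta=\langle U(a,b)^{-1}\rangle_Z$, for the diagonal copy of $Z$ in $K$. To check this we may order the branches. The nodes in question then form a chain with $k\leq2$, the stratum $k=2$ pulls back to $Z$, and $\delta$ is pulled back from $\cG(\fN|\fD)$. On the stratum $k=1$ it restricts to $1$. So Lemma \ref{lem:detect} gives
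\[
\delta=\left\langle\frac{w(u_0,-u_1)\,w(u_1,-u_2)}{w(u_0,-u_2)}\right\rangle_Z .
\]
Along $Z$ the bubble again has three special points, so $(u_0,u_1,-u_2)=(a,0,b)$. For both choices of $w$ we have $w(a,0)w(0,b)/w(a,b)=U(a,b)^{-1}$, which proves the claim. Since $\hat\cC\to\cC$ is injective near $Z$, the norm of $\delta$ is $\theta$.
\end{proof}

\subsection{Contracting rational curves}\label{sec:contract}

Return to the forgetful case of Theorem \ref{thm:universal}. Here $\Mbar_{g,n+1}$ is the universal curve over $\Mbar_{g,n}$, and $\tau\colon\cC\to Y$ is the contraction onto the stabilised family. Let $\theta^{\st}$ be the pull-back to $Y$ of the class $\theta$ of $\Mbar_{g,n+1}$.

\begin{prop}\label{prop:contract}
We have $\tau_*(\theta\cap[\cC])=\theta^{\st}\cap[Y]$. If $(g,n)=(0,2)$, then $\pi_*\theta=0$.
\end{prop}

The proof reduces to torus-equivariant models. In these, the localisation formula expresses a push-forward of $\theta$ as a common factor times a sum over the fixed points of the central fibre. We call the summands \emph{residues}. They are
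\begin{equation}\label{eq:residues}
\frac1a\ \text{ at a smooth point of weight } a,\qquad
U(a,b)^{-1}\,\frac{F(a,b)}{ab}=\frac1a+\frac1b\ \text{ at a node.}
\end{equation}
The factor $F(a,b)$ appears because, at a node, the two branch directions replace the smoothing direction in the base.

\begin{proof}
\emph{Step 1: trees.} Call a subcurve \emph{removable} if it has genus zero, is cut off by one node, and carries at most one marked point. When $(g,n)=(0,2)$, require also that it does not carry $p_1$. Two removable subcurves are nested or disjoint. Define the \emph{size} of one to be its degree in projective space plus its number of marked points. Stability of the map implies that sizes are positive and increase strictly under inclusion.

Let $\cC_j\to B$ be obtained by contracting the removable subcurves of size at most $j$. Its nodes keep their local equations, so $\cC_j$ is smooth and has its own class $\theta_j$. The map $\sigma\colon\cC_{j-1}\to\cC_j$ contracts disjoint smooth rational curves. It is the blow-up of the submanifold $W$ formed by their images, and $W$ is identified with the locus of nodes that disappear. Order the branches so that the second is contracted. Then the normal bundle of $W$ is an extension of $T'\otimes T''$ by $T'$.

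By deformation to the normal cone, $\sigma_*1-1$ is the push-forward from $W$ of a universal power series in the Chern classes of this bundle; cf.\ \cite[\S2.5]{LM}. Hence $\sigma_*\theta_{j-1}-\theta_j$ is the push-forward of a universal power series in $a,b$. We can compute the series for the blow-up of $\bC^2$ with weights $a$ and $F(a,b)$. The exceptional curve has two fixed points, the node and a smooth point of weight $-b$. Their residues add up to that of the origin:
\[
\Big(\frac1a+\frac1b\Big)+\frac1{-b}=\frac1a .
\]
So the series vanishes and $\sigma_*\theta_{j-1}=\theta_j$. We may therefore replace $\cC$ by $\cC_j$ for $j$ large.

If $(g,n)=(0,2)$, what remains is a $\bP^1$-bundle with a section. If $a$ is the Euler class of the normal bundle of the section, then $\pi_*1=1/a+1/(-a)=0$.

\emph{Step 2: chains.} In the stable case, $\tau$ now contracts only chains of rational curves, and is an isomorphism away from the locus $K\subset Y$ of nodes. Lemma \ref{lem:difference} lifts the difference of the two sides to a class in $R^{\lf}_*(K)$. To show that this class vanishes we may pass to a neighbourhood of $K$ and order the branches.

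Let $\fP$ be the total space of $L_0\oplus L_k^{-1}$ over $\fN$, with fibre coordinates $x,y$. Let $\fY\subset\fP$ be the hypersurface $xy=t_1\cdots t_k$. Taking $L_0=\cO(\{x=0\})$ defines a smooth map from our neighbourhood to $\fY$. Under it, $\tau$ is the pull-back of the toric resolution of $\fY$ with charts \eqref{eq:coords}, and $\theta$ and $\theta^{\st}$ are pulled back from the classes given by the same formulae. The locus $K$ is the preimage of $\{x=y=0\}\cap\fY=\fD$.

It is thus enough to treat the corresponding class in $R^{\lf}_*(\fD)=R^*(\fN|\fD)$. Pushing it forward to $\fP$ multiplies its restriction to each stratum by $-u_0u_k$. By Lemma \ref{lem:detect} we need only compare the push-forwards of the two sides at the origin of the $k$th chart of $\fP$. The fixed points of the resolution are the $k$ nodes. After division by $-u_0u_k$, the required identity is the equality of residues
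\[
\sum_{i=1}^k\Big(\frac1{u_{i-1}}-\frac1{u_i}\Big)=\frac1{u_0}-\frac1{u_k}. \qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:universal}]
Apply Proposition \ref{prop:add} to $B$ and to $\Mbar_{g,n}$, and divide. The factors $\rho(e(T^{\st}_{n+1}))$ cancel, leaving $c'=\pi^*c\cdot\theta/\tau^*\theta^{\st}$. The projection formula and Proposition \ref{prop:contract} give $\tau_*(c'\cap[\cC])=c\cap[Y]$. If $(g,n)=(0,2)$, then $\Mbar_{0,3}$ is a point, so $c_{0,3}=\theta\cdot\pi^*A(\cC)$, which pushes forward to zero.
\end{proof}

\subsection{Changing the orientation}\label{sec:orientation}

\begin{lemma}\label{lem:orientation}
For the standard orientation of $MU[1/2]$ there are also $\Sym_n$-invariant units $c_{g,n}$, equal to $1$ on $\Mbar_{g,n}$, for which Theorem \ref{thm:universal} holds.
\end{lemma}

\begin{proof}
The ratio of the two Thom classes is a stable multiplicative characteristic class $\td$. It satisfies $[Y]_{\mathrm{odd}}=\td(TY)\cap[Y]$, where $TY$ is the virtual tangent bundle. Multiply the old $c_{g,n}$ by $\td(T_{\st})$, where $T_{\st}=T\fM_{g,n}-\st^*T\Mbar_{g,n}$. Let $H$ be the relative tangent bundle of $B\to\fM_{g,n}$; its pull-back plays the same role for $B'$. Then
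\[
TB'=T_{\st'}+H+T\Mbar',\qquad TY=T_{\st}+H+T\Mbar' .
\]
Dividing the old identity by the unit $\td(H+T\Mbar')$, which is defined on $Y$, gives the new one. For $(g,n)=(0,2)$ divide by $\td(H)$.
\end{proof}

A complex orientation of a theory $\bE$ in which $2$ is invertible is a ring map $MU[1/2]\to\bE$. From now on $c_{g,n}$ denotes the image of the class of Lemma \ref{lem:orientation}. If the orientation of $\bE$ is odd, the factor $\td(T_{\st})$ maps to $1$.

\section{Gromov--Witten invariants and their axioms}\label{sec:GW}

\subsection{Global charts}\label{sec:charts}

Let $\bE$ be a complex oriented $K_p(h)$-local theory with $h\geq1$, or complex $K$-theory. We use the following results of \cite{AMS}.

\begin{enumerate}
\item[(C1)] \cite[\S3]{AMS} A stably complex global Kuranishi chart $\bT=(G,\cT,V,s)$ has cohomology and homology groups, and a virtual class $[\bT]$, the localised Euler class of $V$. Push-forward is functorial, respects external products and satisfies the projection formula. For representable maps it is the usual Gysin map. Virtual classes are preserved by equivalences and products, and compact complex orbifolds satisfy Poincar\'e duality.

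\item[(C2)] \cite[\S\S4.4--4.9, 4.13, 7.2]{AMS} The space $\Mbar_{g,n}(X,J,\beta)$ has such a chart $\bT_{g,n}(\beta)$, well defined up to equivalence and cobordism. The thickening $\cT$ submerses onto a smooth quasi-projective variety $B$ of stable maps to projective space, whose family of domains is versal. Evaluation and stabilisation extend to $\cT$.

\item[(C3)] \cite[\S4.10]{AMS} The pull-back of $\bT_{g,n}(\beta)$ along $\cC\to B$ is equivalent to $\bT_{g,n+1}(\beta)$, provided that $\beta\neq0$ or $2g-2+n>0$.

\item[(C4)] \cite[\S\S4.11, 4.12, 7.3]{AMS} For the gluing maps, the pull-back of $\bT_{g,n}(\beta)$ along $B'\to B$ is equivalent to the derived preimage of the diagonal of $X\times X$ in
\[
\coprod_{\beta_1+\beta_2=\beta}\bT_{g_1,n_1+1}(\beta_1)\times\bT_{g_2,n_2+1}(\beta_2),\qquad\text{respectively}\qquad\bT_{g-1,n+2}(\beta).
\]
\end{enumerate}
These equivalences change framings and perturbation data but not domains. They therefore commute with the maps to the stacks of prestable curves, and preserve the classes $c_{g,n}$.

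\subsection{The axioms}

Now let $\bE$ be $K_p(h)$-local with $p$ odd. Using Poincar\'e duality, define for $2g-2+n>0$
\begin{equation}\label{eq:Omega}
\Omega_{g,n}(\beta)=(\st\times\ev)_*\big(c_{g,n}\cap[\bT_{g,n}(\beta)]\big)\in E^*(\Mbar_{g,n}\times X^n).
\end{equation}
By (C1) and (C2) this depends only on the deformation class of $\omega$. It has the same degree as the uncorrected class $I_{g,n}(\beta)$ of \cite{AMS}. The two agree whenever all domains are stable, in particular for $\beta=0$.

Write $\int_X$ for push-forward along the last factor of $X$. Write $\tr$ for the operation which restricts to the diagonal in the two factors of $X$ belonging to a pair of glued points, and then pushes forward along that diagonal copy of $X$.

\begin{theorem}\label{thm:main}
Let $p$ be odd, $\bE$ any complex oriented $K_p(h)$-local theory, and $X$ any closed symplectic manifold. With $\phi$ denoting the relevant map in \eqref{eq:phi}, the following hold.
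\begin{enumerate}
\item \emph{(Symmetry)} $\Omega_{g,n}(\beta)$ is $\Sym_n$-invariant.
\item \emph{(Splitting)} $\phi^*\Omega_{g,n}(\beta)=\sum_{\beta_1+\beta_2=\beta}\tr\big(\Omega_{g_1,n_1+1}(\beta_1)\times\Omega_{g_2,n_2+1}(\beta_2)\big)$.
\item \emph{(Genus reduction)} $\phi^*\Omega_{g,n}(\beta)=\tr\Omega_{g-1,n+2}(\beta)$.
\item \emph{(Forgetful)} $\phi^*\Omega_{g,n}(\beta)=\int_X\Omega_{g,n+1}(\beta)$.
\item \emph{(Unit)} $\int_X\Omega_{0,3}(\beta)$ is the class of the diagonal if $\beta=0$, and is zero otherwise.
\end{enumerate}
\end{theorem}

\begin{proof}
Symmetry follows from that of $c_{g,n}$ and from independence of the chart.

For (2)--(4), let $\bT=\bT_{g,n}(\beta)$ and let $\bT'$ be its pull-back along $B'\to B$. Let $\gamma\in E^*(\Mbar'\times\Mbar_{g,n})$ be the Gysin image of $1$ under the graph of $\phi$. Since $\st$ is flat, the pull-back of $\gamma$ to $\Mbar'\times B$ is the image of $[Y]$. Let $j\colon B'\to\Mbar'\times B$ be the natural map, which is proper and representable. Theorem \ref{thm:universal} gives
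\begin{equation}\label{eq:kernel}
\gamma\cdot c=j_*c'\quad\text{in } E^*(\Mbar'\times B).
\end{equation}
Pull this back along the submersion $\cT\to B$, and multiply by the localised Euler class of $V$. We obtain
\[
(\gamma\cdot c)\cap[\Mbar'\times\bT]=j_*(c'\cap[\bT']).
\]
Both sides have compact support, although $B$ need not be compact, so we can push them forward to $\Mbar'\times X^n$.

On the left, push first to $\Mbar'\times\Mbar_{g,n}\times X^n$. By (C1) the result is $\gamma\cdot\Omega_{g,n}(\beta)$, which is the Gysin image of $\phi^*\Omega_{g,n}(\beta)$ under the graph. The graph is a section of the projection to $\Mbar'$. Therefore
\[
\phi^*\Omega_{g,n}(\beta)=(\st'\times\ev)_*(c'\cap[\bT'])\quad\text{in }E^*(\Mbar'\times X^n).
\]
Now (4) follows from (C3). The virtual class of the derived preimage of the diagonal pushes forward to the cap product of the ambient virtual class with the class of the diagonal. Hence (2) and (3) follow from (C4). The sum in (2) is finite by Gromov compactness.

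In (5) with $\beta=0$, the moduli space is $X$ and $c_{0,3}=1$. For $\beta\neq0$, (C3) and base change along $\cT\to B$ give
\[
\int_X\Omega_{0,3}(\beta)=\ev_*\big(\pi_*(c_{0,3})\cap[\bT_{0,2}(\beta)]\big),
\]
which vanishes by Theorem \ref{thm:universal}.
\end{proof}

Let $E^*(X;\Lambda)$ be the group of series $\sum\alpha_iq^{s_i}$ with $\alpha_i\in E^*(X)$ and real exponents $s_i\to\infty$. When $E^*(X)$ is free, as it always is for $K_p(h)$, the theorem says that the classes $\sum_\beta\Omega_{g,n}(\beta)q^{\omega(\beta)}$ form a cohomological field theory with unit in the usual sense. In general, define
\begin{equation}\label{eq:product}
\alpha_1*\alpha_2=\sum_\beta q^{\omega(\beta)}\,(\mathrm{pr}_3)_*\big(\Omega_{0,3}(\beta)\cdot(\alpha_1\times\alpha_2\times1)\big).
\end{equation}

\begin{cor}\label{cor:product}
The product $*$ on $E^*(X;\Lambda)$ is associative and graded commutative, with unit $1$. It satisfies $\int_X(\alpha_1*\alpha_2)\,\alpha_3=\int_X\alpha_1\,(\alpha_2*\alpha_3)$.
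\end{cor}

\begin{proof}
The class $\Omega_{0,4}(\beta)$ has the same restriction to all points of $\Mbar_{0,4}$, so splitting gives associativity. The other claims follow from (1) and (5).
\end{proof}

\subsection{Complex $K$-theory}

In complex $K$-theory the argument above allows us to use Lee's algebraic proof of the forgetful axiom \cite{Lee} without compactifying $B$.

\begin{prop}\label{prop:K}
The uncorrected invariants in complex $K$-theory satisfy $\phi^*I_{g,n}(\beta)=\int_XI_{g,n+1}(\beta)$ whenever $2g-2+n>0$.
\end{prop}

\begin{proof}
It suffices to prove \eqref{eq:kernel} with $c=c'=1$. The map $\tau$ contracts trees of rational curves, so $R\tau_*\cO_{\cC}=\cO_Y$. By flatness of $\st$, the direct image of $\cO_Y$ on $\Mbar_{g,n+1}\times B$ represents the pull-back of $\gamma$. So \eqref{eq:kernel} holds in equivariant algebraic $K$-theory. For smooth quasi-projective varieties, the map to equivariant topological $K$-theory commutes with pull-back and with projective push-forward \cite{BFM,Thomason}.
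\end{proof}

\section{The prime two}\label{sec:two}

\subsection{An obstruction}

The space $\Mbar_{0,n}(\bP^1,1)$ is regular and is a smooth projective variety. The next result allows any symmetric correction of its fundamental class, whether or not it is pulled back from $\fM_{0,n}$.

\begin{theorem}\label{thm:obstruction}
Let $\bE\neq0$ be a complex oriented $K_2(h)$-local theory, and let $n=2^h+2$. Let $c\in E^0(\Mbar_{0,n}(\bP^1,1))$ be a $\Sym_n$-invariant class which restricts to $1$ at a point. Then
\[
\Phi=\st_*\big(c\cdot\ev_1^*[\mathrm{pt}]\cdot\ev_2^*[\mathrm{pt}]\big)\in E^*(\Mbar_{0,n})
\]
is non-zero. If $h\geq2$, it is not pulled back from a point.
\end{theorem}

The forgetful axiom would make $\Phi$ a pull-back from $\Mbar_{0,3}$, and the unit axiom would then make it zero. So a non-zero $K_p(h)$-local theory admits symmetric corrections satisfying Theorem \ref{thm:main} \emph{if and only if $p$ is odd}. For $h\geq2$ the forgetful axiom alone fails, so deforming the pairing does not help. For $h=1$ it may help, as Proposition \ref{prop:K} suggests; we do not decide this for general $K_2(1)$-local theories.

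\begin{proof}
Let $m=2^h$ and let $I_h=(2,v_1,\dots,v_{h-1})\subset E^*(\mathrm{pt})$. In the non-zero ring $K_2(h)_*\bE$ the ideal $I_h$ maps to zero and $v_h$ maps to a unit. Hence $v_h\notin I_h$. Since $[2](u)\equiv v_hu^m$ modulo $(I_h,u^{m+1})$, we have
\begin{equation}\label{eq:inverse}
\bar u\equiv u+v_hu^m \mod (I_h,u^{m+1}).
\end{equation}

Let $W=\ev_1^{-1}(0)\cap\ev_2^{-1}(\infty)$. By homogeneity of $\bP^1$ it is cut out transversely; it has dimension $m$, and $\Phi=\st_*(c|_W)$. The group $\Sym_m$ acts on $W$ by permuting the points labelled by $N=\{3,\dots,n\}$. There is also an involution $\iota$, which exchanges $p_1$ and $p_2$ and composes the map with $z\mapsto1/z$. Both preserve $c|_W$, because $PGL_2(\bC)$ is connected.

For $\emptyset\neq S\subset N$, let $D_S\subset W$ be the divisor where a node cuts off a subcurve of degree zero carrying exactly the points $\{1\}\cup S$. Put $D'_N=\iota(D_N)$, which is disjoint from $D_N$. The derivative of the map at $p_1$ vanishes simply along each $D_S$, so $T_1^*=\cO(\sum_SD_S)$. The point $p_1$ lies on a subcurve contracted by stabilisation exactly along $D'_N$, so $T_1^*=(\st^*T_1^*)(D'_N)$. Set
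\[
\psi=e(\st^*T_1^*),\quad \xi=e(\cO(D_N)),\quad \xi'=\iota^*\xi,\quad \zeta=e\Big(\cO\Big(\sum_{S\neq N}D_S\Big)\Big).
\]
As $\xi\xi'=0$, the two expressions for $T_1^*$ give $\psi=F(\xi+\overline{\xi'},\zeta)$.

We claim that $\int_W\zeta y$ is divisible by $2$ for every $\Sym_m$-invariant $y$. Expand $\zeta$ as a formal sum of the classes $e(\cO(D_S))$, and group the monomials by the collection of subsets $S$ that occur in them. Two divisors $D_S$ meet only if the subsets are nested, so only chains of subsets contribute. The stabiliser of a chain fixes its smallest member $S$. The size of its orbit is therefore a multiple of $\binom{m}{|S|}$, which is even because $0<|S|<m=2^h$. This proves the claim.

Using the claim and then $\iota$, we get for $j\geq1$
\[
\int_Wc\,\psi^j\equiv\int_Wc\,(\xi^j+\overline{\xi'}{}^{\,j})=\int_Wc\,(\xi^j+\bar\xi^{\,j})\mod 2 .
\]
For dimension reasons $\xi^{m+1}=0$ and $c\,\xi^m=\xi^m$. The divisor $D_N$ is a copy of $\Mbar_{0,m+2}$ with normal bundle $T_1$, and $\int_{\Mbar_{0,m+2}}e(T_1^*)^{m-1}=1$. Thus $\int_W\xi^m=\pm1$. Now \eqref{eq:inverse} shows that, modulo $I_h$,
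\[
\int_{\Mbar_{0,n}}\Phi\cdot e(T_1^*)^j\equiv
\begin{cases}v_h& j=1,\\ 0& j\geq2.\end{cases}
\]
The case $j=1$ gives $\Phi\neq0$. If $h\geq2$ and $\Phi\in E^*(\mathrm{pt})$, then $j=m-1$ gives $\Phi\in I_h$, and $j=1$ gives the contradiction $v_h\in I_h$.
\end{proof}

Mapping to $L_{K_2(h)}MU$ shows that the same obstruction is present in $MU$ and in its $2$-completion.

\subsection{Curves with an output}

The obstruction uses the symmetry between all marked points. We now single out one point $p_0$ as the output, and call the others inputs. When a curve is cut at a separating node, the new point on the piece not containing $p_0$ becomes the output of that piece.

\begin{theorem}\label{thm:rooted}
There are $\Sym_n$-invariant units $c^{\mathrm{out}}_{g,1+n}\in MU^0(\fM_{g,1+n})$, equal to $1$ on $\Mbar_{g,1+n}$, with the following property. For every prime $p$ and every complex oriented $K_p(h)$-local theory, the classes they define by \eqref{eq:Omega} are symmetric in the inputs and satisfy the splitting axiom in all genera. In genus zero they satisfy the forgetful and unit axioms for the inputs.
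\end{theorem}

In particular, $E^*(X;\Lambda)$ itself is an algebra over the $\bE$-homology of the Deligne--Mumford operad, and \eqref{eq:product}, with the third point as output, is associative and graded commutative with unit $1$.

\begin{proof}
The argument of Section \ref{sec:GW} applies once we have the corresponding cases of Theorem \ref{thm:universal} for $R=MU$. Order the branches at each separating node so that the first is on the side of the output; no double covers will then be needed. Replace the series of Section \ref{sec:classes} by
\[
U(a,b)=\frac{F(a,b)}{a-\bar b},\qquad r(b)=U(\bar b,b)^{-1},\qquad \lambda(a,b)=U(a,b)\,r(b).
\]
Then $\lambda\equiv1\bmod F(a,b)$, $\lambda(a,0)=1$ and $U(0,b)=-b/\bar b$. Let $Z^{\mathrm{sep}}$ be the locus of separating nodes. Put
\[
A=\Nm_{Z^{\mathrm{sep}}}(\lambda)\cdot r(e(T_0)),\qquad c^{\mathrm{out}}=A/\st^*A .
\]

\emph{Cutting a node.} Cutting at a separating node preserves which other nodes separate, and the order of their branches. The classes of Section \ref{sec:cut} become
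\[
\mu=\frac{\prod_j\lambda(u_{j-1},\bar u_j)}{\lambda(u_0,\bar u_k)},\qquad
\mu'_i=\frac{r(\bar u_i)}{r(\bar u_k)}\prod_{j\neq i}\lambda(u_{j-1},\bar u_j).
\]
With $\Pi=r(\bar u_k)^{-1}\prod_j\lambda(u_{j-1},\bar u_j)$, we have $F(u_{i-1},\bar u_i)\mu'_i=\Pi(u_{i-1}-u_i)$ and $F(u_0,\bar u_k)\mu=\Pi(u_0-u_k)$. The sum telescopes as in \eqref{eq:telescope}.

\emph{Adding an input in genus zero.} Step 1 of Proposition \ref{prop:add} is not needed, since $A$ does not involve the inputs. In Step 2 an input contributes $\langle\lambda(u_0,\bar u_1)\rangle$ with $u_1=0$, which is $1$. At the output the chain is read from the bubble, so that $L_1^{-1}=\pi^*T_0$ and $L_0^{-1}$ is the new tangent line. The contribution is $\langle\lambda(u_0,\bar u_1)r(\bar u_0)/r(\bar u_1)\rangle$ with $u_0=0$. Step 3 applies with $w=\lambda$. We obtain $A(\cC^+)=\theta\cdot\pi^*A(\cC)$, where now
\[
\theta=\big\langle U(0,b)/U(a,b)\big\rangle_Z\cdot\big\langle U(0,e(T_0))\big\rangle_{p_0}.
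\]

\emph{Contracting.} We follow Proposition \ref{prop:contract}; in the two-pointed case we keep the component containing the output. In Step 1, contracting a subcurve which carries $p_0$ changes $T_0$ by the divisor $W\subset B$. The resulting change in the term of $\theta$ supported on $p_0$ is again the push-forward from $W$ of a universal series. In Step 2 the factor at $p_0$ is pulled back from $Y$, and can be removed. So it remains only to check the identities between residues. In place of \eqref{eq:residues}, these are
\[
\frac1a\ \text{ at an ordinary point of weight } a,\qquad
-\frac1{\bar b}\ \text{ at an output of weight } b,\qquad
\frac1a-\frac1{\bar b}\ \text{ at a node.}
\]
For an exceptional curve without, respectively with, the output, the identities read
\[
\Big(\frac1a-\frac1{\bar b}\Big)+\frac1{\bar b}=\frac1a,\qquad
-\frac1a+\Big(\frac1a-\frac1{\bar b}\Big)=-\frac1{\bar b}.
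\]
The identity for chains is unchanged. For the final $\bP^1$-bundle the sum is $-1/\bar b+1/\bar b=0$.
\end{proof}

\begin{cor}
The ring $K_2(h)^*(X;\Lambda)$ has an associative quantum deformation with unit $1$.
\end{cor}

\begin{proof}
The spectrum $K_2(h)$ is an associative algebra in the homotopy category of $MU$-modules \cite{Strickland}, so $MU$ maps centrally to it. Since $MU\to L_{K_2(h)}MU$ is a $K_2(h)$-equivalence, the same is true of $L_{K_2(h)}MU$. Use in \eqref{eq:product} the images of the classes which Theorem \ref{thm:rooted} gives for $L_{K_2(h)}MU$. They are central, and the proofs of associativity and unitality never change the order of the inputs.
\end{proof}

\section{Quantum cobordism}\label{sec:MU}

Fix a prime $p$, and let $\MUhat$ be the $p$-completion of $MU$. Locality was used only to push forward along the non-representable map $\st\times\ev$. The axioms themselves involve just pull-backs, products and $\int_X$. We show that these operations survive a limit in the height.

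\subsection{A limit over heights}

Let $\bE_h=L_{K_p(h)}MU$. Its coefficient ring $E_h^*$ is the completion of $v_h^{-1}MU^*$ at $I_h=(p,v_1,\dots,v_{h-1})$; see \cite[\S7]{HS}. This ring is Landweber exact, so $E_h^*(Y)=MU^*(Y)\otimes_{MU^*}E_h^*$ for finite complexes $Y$. Choose polynomial generators of $MU_{(p)}^*$ which include all the $v_j$, and choose a non-principal ultrafilter on the positive integers.

\begin{lemma}\label{lem:limit}
For CW complexes $Y$ with finite skeleta there are homomorphisms
\[
\mathrm{Lim}\colon\prod_{h\geq1}E_h^d(Y)\to\MUhat{}^d(Y)
\]
which commute with pull-backs, with products, and with push-forward along $Y\times X\to Y$. They send the sequence of images of a class in $MU^d_{(p)}(Y)$ to the image of that class.
\end{lemma}

\begin{proof}
First let $Y$ be finite. The module $M=MU_{(p)}^*(Y)$ is finitely presented over $MU_{(p)}^*$ \cite{CS}. Let $J_N$ be the ideal generated by $p^N$ and all elements of degree less than $-2N$. Then $Q=MU_{(p)}^*/J_N$ and $M/J_NM$ are finite.

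For $p^h-1>N$, make $Q[v]$ an $MU_{(p)}^*$-algebra by sending $v_h$ to $v$ and every other generator to its residue class. The image of $I_h$ is nilpotent, so this map extends to $E_h^*\to Q[v^{\pm1}]$. Tensoring with $M$ gives ring maps
\begin{equation}\label{eq:zigzag}
E_h^*(Y)\longrightarrow M\otimes Q[v^{\pm1}]\longleftarrow M\otimes Q[v]\xrightarrow{\ v=0\ }M/J_NM .
\end{equation}
They commute with all maps induced by $MU_{(p)}^*$-linear maps of $M$, in particular with pull-backs and with $\int_X$.

For large $h$, a fixed finite presentation of $M$ does not involve $v_h$, and so $M\otimes Q[v]\cong(M/J_NM)[v]$. The module $M/J_NM$ lives in finitely many degrees, while $|v|=-2(p^h-1)$. Hence, in any fixed degree $d$, the last two maps in \eqref{eq:zigzag} are bijective once $h$ is large. For such $h$ we obtain maps
\[
E_h^d(Y)\to(M/J_NM)^d .
\]
Any given compatibility with a sum, a product, a pull-back, $\int_X$, or the passage from $N+1$ to $N$ holds for all large $h$.

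Given a sequence $(y_h)$, its images lie in the finite set $(M/J_NM)^d$. Exactly one value is therefore taken on a set of $h$ belonging to the ultrafilter. These values are compatible as $N$ varies. Since $M$ is bounded above in degree, they define an element of
\[
\varprojlim_N\,(M/J_NM)^d=M^d\otimes\bZ_p=\MUhat{}^d(Y).
\]
This is $\mathrm{Lim}(y_h)$. It has the stated properties because the ultrafilter contains all cofinite sets and is closed under finite intersections.

The groups $\MUhat{}^d$ of finite complexes are profinite, so their $\varprojlim^1$ terms vanish. For general $Y$, the group $\MUhat{}^d(Y)$ is thus the inverse limit over the skeleta, and $\mathrm{Lim}$ extends by naturality.
\end{proof}

\subsection{The invariants}

\begin{theorem}\label{thm:MU}
For $p$ odd, every closed symplectic manifold $X$ has deformation invariants
\[
\Omega_{g,n}(\beta)\in\MUhat{}^*(\Mbar_{g,n}\times X^n)
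\]
which satisfy all five axioms of Theorem \ref{thm:main}. For every $p$ there are invariants with an output which satisfy the conclusions of Theorem \ref{thm:rooted}. If the stable maps in $\Mbar_{g,n}(X,J,\beta)$ have no non-trivial automorphisms, the corresponding invariant is the ordinary Gysin image of the corrected virtual class in cobordism.

The same statements hold in every $p$-complete complex oriented theory.
\end{theorem}

\begin{proof}
The Borel construction of $\Mbar_{g,n}\times X^n$ has a model with finite skeleta. Apply $\mathrm{Lim}$ to the classes given by Theorem \ref{thm:main}, or by Theorem \ref{thm:rooted}, for the theories $\bE_h$. Each instance of an axiom is an identity with finitely many terms, built from pull-backs, products and $\int_X$. Its terms are indexed by a set independent of $h$. So Lemma \ref{lem:limit} shows that it holds in the limit.

If there are no automorphisms, $G$ acts freely near the zero locus and $\st\times\ev$ is representable. The right side of \eqref{eq:Omega} is then defined in $MU_{(p)}$, and maps to the class for $\bE_h$ for every $h$. The last assertion of Lemma \ref{lem:limit} identifies the limit.

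Finally, the orientation of a $p$-complete theory extends to a ring map from $\MUhat$, and this map preserves the axioms.
\end{proof}

\begin{cor}
For every closed symplectic manifold $X$ and every prime $p$, formula \eqref{eq:product} defines an associative, graded commutative product on $\MUhat{}^*(X;\Lambda)$ with unit $1$. For odd $p$, the product given by the symmetric invariants is Frobenius for the Poincar\'e pairing. \qed
\end{cor}

\end{document}
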